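\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{Approximation of embedded surfaces in area and in energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every topological embedding of a compact surface into $\RR^3$ is a uniform limit of smooth embeddings whose areas converge to its Lebesgue area. We also prove that every embedding of a closed planar Lipschitz domain into $\RR^3$ with finite Dirichlet energy is a strong $W^{1,2}$ limit of smooth embeddings. This solves the Ball--Evans approximation problem for membranes at the critical exponent. The surfaces may be wild and may have positive volume.
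\end{abstract}

\section{Introduction}

A continuous injective map $u$ of a compact surface $M$ into $\RR^3$ can be far from smooth. Its image may be wild, like the Alexander horned sphere, and it may have positive volume even when the Lebesgue area
\[
L(u)=\inf\Bigl\{\liminf_{k\to\infty}\operatorname{Area}(w_k)\colon w_k\text{ smooth},\ w_k\to u\text{ uniformly}\Bigr\}
\]
is finite~\cite{Bes}. There are two classical ways to smooth such a map. The definition of $L(u)$ supplies approximations of the correct area, but they may intersect themselves. Bing's theorem~\cite{Bing} supplies approximations that are embedded, but it says nothing about their area. Can one sequence serve both purposes?

The same question can be asked about Sobolev norms. For homeomorphisms between domains of equal dimension it is the Ball--Evans problem~\cite{Ball,Hencl}, which comes from elasticity, where injectivity expresses the impenetrability of matter. The planar case was solved by Iwaniec, Kovalev and Onninen, first in $W^{1,2}$~\cite{IKO1} and then in $W^{1,p}$ for $1<p<\infty$~\cite{IKO2}, and by Hencl and Pratelli for $p=1$~\cite{HP}. A solution in three dimensions appears in the recent preprints~\cite{OA}, and there are counterexamples in higher dimensions~\cite{HV}. In codimension one, injective approximation of Sobolev curves in the plane was studied by Bene\v{s}ov\'a, Campbell, Hencl and Kru\v{z}\'ik~\cite{BCHK} in connection with elastic rods. These theorems do not cover a membrane, that is, a map from a planar domain into $\RR^3$. Such a map need not be the restriction of any homeomorphism between three-dimensional domains (Example~\ref{wild}).

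We have not found either question answered for surfaces in $\RR^3$. Our main results answer the first one in full, and the second one for the Dirichlet energy.

\begin{theorem}\label{thm-area}
Let $M$ be a compact smooth surface, with or without boundary, and let $u\colon M\to\RR^3$ be an embedding. Then there are smooth embeddings $v_k\colon M\to\RR^3$ such that $v_k\to u$ uniformly and $\operatorname{Area}(v_k)\to L(u)$.
\end{theorem}

\begin{theorem}\label{thm-energy}
Let $\Omega\subset\RR^2$ be a bounded Lipschitz domain and let $u\colon\overline\Omega\to\RR^3$ be an embedding of class $W^{1,2}(\Omega)$. Then there are smooth embeddings $v_k$ of neighborhoods of $\overline\Omega$ into $\RR^3$ such that $v_k\to u$ uniformly on $\overline\Omega$ and strongly in $W^{1,2}(\Omega)$.
\end{theorem}

By triangulating the maps $v_k$ one obtains piecewise linear embeddings with the same properties. Thus the Lebesgue area of an embedded surface can be computed with embedded polyhedra alone. Neither theorem assumes tameness, and Theorem~\ref{thm-energy} makes no assumption on the rank of $Du$.

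To prove Theorem~\ref{thm-area} we use Bing's approximation only near a fine graph in $M$, cancel its area by a deformation of $\RR^3$, and remove the remaining self-intersections with the Meeks--Yau theorem. For Theorem~\ref{thm-energy} we must also control the lengths of the edges of a grid. Once this is done, each square of the grid can be reparameterized almost conformally.

Sections~\ref{sec-conformal} and~\ref{sec-tools} prepare the proof of Theorem~\ref{thm-area}, which is given in \S\ref{sec-area}. The length estimates are in \S\ref{sec-length} and the reparameterization is in \S\ref{sec-square}. They are combined in \S\ref{sec-energy} to prove Theorem~\ref{thm-energy}. Section~\ref{sec-examples} discusses the scope of the results.

\emph{Notation and terminology}: An \emph{embedding} of a compact space is a continuous injective map; a \emph{smooth embedding} is also required to be an immersion. For a map $v$ from a surface into $\RR^3$ we write $Jv=|\partial_1v\times\partial_2v|$ and
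\[
A(v,X)=\int_X Jv,\qquad E(v,X)=\int_X|Dv|^2,
\]
omitting $X$ when it is the whole domain. Matrices carry the Hilbert--Schmidt norm, so $E\ge 2A$. The length of the restriction of $v$ to a curve or graph $G$ is $\ell(v,G)$. The open unit disk is $\DD$. A uniform limit of homeomorphisms between closed disks is \emph{monotone}: preimages of continua are continua.

We use the classical fact that $L(u)=A(u)$ for continuous $W^{1,2}$ maps of a compact smooth planar surface~\cite{Mo33,GZ}. Applied to disjoint disks, it shows that $A(u,U)\le\liminf A(v_k,U)$ for every open set $U$ whenever smooth maps $v_k$ converge to such a $u$ uniformly. For these sequences, therefore,
\begin{equation}\label{measures}
A(v_k)\to A(u)\quad\Longrightarrow\quad Jv_k\,dx\to Ju\,dx\ \text{ weakly as measures.}
\end{equation}

\section{Limits of conformal parameterizations}\label{sec-conformal}

The first lemma is a form of Morrey's representation theorem~\cite{Mo35}. We include the proof because we need the approximating sequence as well as its limit.

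\begin{lemma}\label{morrey}
Let $\Delta$ be a smooth closed disk, $u\colon\Delta\to\RR^3$ an embedding, and $w_k$ smooth maps of bounded area that converge to $u$ uniformly. After passing to a subsequence, there are diffeomorphisms $\phi_k\colon\overline\DD\to\Delta$ converging uniformly to a monotone map $\phi$ with $u\circ\phi\in W^{1,2}(\DD)$. If $A(w_k)\to L(u)$, then $w_k\circ\phi_k\to u\circ\phi$ strongly in $W^{1,2}(\DD)$.
\end{lemma}

\begin{proof}
Add a small multiple of a fixed Riemannian metric to the pullback of the Euclidean metric by $w_k$, so that the area grows by less than $1/k$. Let $\phi_k$ be a conformal map of $\overline\DD$ onto this Riemannian disk that sends three fixed boundary points to three fixed boundary points. Then $c_k=w_k\circ\phi_k$ satisfies $E(c_k)\le 2A(w_k)+2/k$.

By the Courant--Lebesgue lemma, for $z\in\overline\DD$ and small $\rho$ there is $r\in(\rho,\sqrt\rho)$ such that $\gamma=\overline\DD\cap\partial B(z,r)$ satisfies $\ell(c_k,\gamma)\le C(\log(1/\rho))^{-1/2}$. Since $u^{-1}$ is uniformly continuous, $\phi_k(\gamma)$ has small diameter when $\rho$ is small and $k$ is large. Hence it cuts off a small part of $\Delta$. The normalization forces this part to be $\phi_k(\overline\DD\cap B(z,r))$. So the maps $\phi_k$ are equicontinuous, and a subsequence converges to a monotone map $\phi$. Then $c_k\to c=u\circ\phi$ uniformly and weakly in $W^{1,2}$.

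The maps $c\circ\phi_k^{-1}$ converge to $u$ uniformly, so $L(u)\le L(c)=A(c)$. If $A(w_k)\to L(u)$, it follows that $\limsup E(c_k)\le 2L(u)\le E(c)$, and the convergence is strong.
\end{proof}

\begin{lemma}\label{lines}
Let $u\colon M\to\RR^3$ be an embedding with $L(u)<\infty$. For almost every line parallel to a given direction, the preimage of the line contains no nondegenerate continuum that lies in $\inte M$.
\end{lemma}

\begin{proof}
Cover $\inte M$ by the interiors of countably many smooth closed disks. Passing to a subcontinuum, it suffices to consider a continuum $\Gamma$ in the interior of one such disk $\Delta$. Take $\phi$ from Lemma~\ref{morrey}. Choose a countable dense family of horizontal chords of $\DD$ on which $u\circ\phi$ is absolutely continuous, and a similar family of vertical chords. The nondegenerate continuum $\phi^{-1}(\Gamma)$ meets one of these chords. Therefore $u(\Gamma)$ meets a fixed countable union of rectifiable curves, and almost every line in the given direction misses this union.
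\end{proof}

\section{Staircase maps and removal of self-intersections}\label{sec-tools}

Let $h>0$ and $\psi(s)=h\lfloor s/h\rfloor+h/2$. For $0<\delta<h/4$ let $\psi_\delta$ be the convolution of $\psi$ with a standard even mollifier supported in $[-\delta,\delta]$. The function $\psi_\delta$ rises by $h$ across the $\delta$-neighborhood of each point of $h\ZZ$, is locally constant elsewhere, and satisfies $0\le\psi_\delta'\le Ch/\delta$.

Given orthonormal coordinates $y_1,y_2,y_3$ and $t\in[0,h)^3$, we call the planes $\{y_i=t_i+mh\}$, $m\in\ZZ$, the \emph{walls}. Let $\Lambda_t$ be the union of the lines in which two walls meet, and put
\[
\omega_{t,\delta}(y)=\prod_{i=1}^3\bigl(1+\psi_\delta'(y_i-t_i)\bigr).
\]
For each $y$ the mean of $\omega_{t,\delta}(y)$ over $t$ is $8$. By Fatou's lemma, every finite measure $\nu$ and Borel set $X$ satisfy
\begin{equation}\label{mean}
h^{-3}\int_{[0,h)^3}\Bigl(\liminf_{n\to\infty}\int_X\omega_{t,1/n}\,d\nu\Bigr)dt\le 8\nu(X).
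\end{equation}
The next lemma, used with this averaging, is a localized variant of the Federer--Fleming deformation~\cite{FF}.

\begin{lemma}\label{stair}
Let $K$ be a compact subset of an open set $O\subset\RR^3$, and let $7h<\dist(K,\RR^3\setminus O)$. For all $t$ and $\delta$ as above there is a smooth map $S\colon\RR^3\to\RR^3$ such that:
\begin{itemize}
\item[(a)] $|S-\id|<h$, and $S$ is a $C^1$ limit of diffeomorphisms supported in a fixed compact subset of $O$;
\item[(b)] $S_i(y)=t_i+\psi_\delta(y_i-t_i)$ for $i=1,2,3$ whenever $\dist(y,K)<2h$;
\item[(c)] $DS(y)$ multiplies areas by at most $C\omega_{t,\delta}(y)$, with $C$ absolute.
\end{itemize}
\end{lemma}

\begin{proof}
Let $d(y)=\max(0,5h-\dist(y,K))$, and let $F_i(y)$ be the median of
\[
y_i-d(y),\qquad t_i+\psi(y_i-t_i),\qquad y_i+d(y).
\]
These three functions are nondecreasing in $y_i$ and $1$-Lipschitz in the other variables. Convolve $F_i$ with the product of three copies of the mollifier. The result $\widetilde F_i$ satisfies
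\[
|\widetilde F_i-y_i|\le h/2,\qquad 0\le\partial_i\widetilde F_i\le 2+\psi_\delta'(y_i-t_i),\qquad|\partial_j\widetilde F_i|\le1\quad(j\ne i).
\]
It equals $y_i$ when $\dist(y,K)\ge6h$, and it equals $t_i+\psi_\delta(y_i-t_i)$ when $\dist(y,K)\le4h$.

Let $S^{(i)}$ be the map that replaces the $i$th coordinate by $\widetilde F_i$ and keeps the other two. Set $S=S^{(3)}\circ S^{(2)}\circ S^{(1)}$. For $0<\eta<1$ each map $(1-\eta)S^{(i)}+\eta\id$ is a diffeomorphism, and (a) and (b) follow. The $2\times2$ minors of $DS^{(i)}$ are bounded by $2+\psi_\delta'(y_i-t_i)$. Since the factors that precede $S^{(i)}$ do not change $y_i$, we obtain (c).
\end{proof}

We use the following theorem of Meeks and Yau~\cite{MY1,MY2}. Let $W$ be a compact Riemannian $3$-manifold with strictly convex boundary, and let $\gamma\subset\partial W$ be a smooth Jordan curve that is contractible in $W$. Then the least area among maps of the disk into $W$ spanning $\gamma$ is attained by a smooth embedding, which meets $\partial W$ only along $\gamma$ and does so transversally.

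\begin{lemma}\label{dehn}
Let $w\colon M\to\RR^3$ be smooth, let $D_1,\dots,D_m\subset\inte M$ be disjoint smooth closed disks, and let $N=M\setminus\bigcup_j\inte D_j$. Suppose that
\begin{itemize}
\item[(i)] $w$ is an injective immersion on a neighborhood $U$ of $N$, and $w^{-1}(w(U))=U$;
\item[(ii)] the sets $w(D_j)$ are pairwise disjoint.
\end{itemize}
Then for every $\eps>0$ there is a smooth embedding $v\colon M\to\RR^3$ with $A(v)\le A(w)+\eps$ and $|v-w|\le\eps+\max_j\diam w(D_j)$.
\end{lemma}

\begin{proof}
Choose disjoint open sets $O_j\supset w(D_j)$, each within distance $\eps/2$ of $w(D_j)$. Fix $j$ and let $\gamma=w(\partial D_j)$. By (i), a tubular neighborhood of $\gamma$ has coordinates $(\theta,s,z)$ in which $w(M)$ is $\{z=0\}$ and $w(D_j)$ is $\{z=0,\ s\ge0\}$. The closures of $w(\inte D_j)$ and $w(M\setminus D_j)$ meet only along $\gamma$. A partition of unity therefore gives a smooth function $F$ on $\RR^3$ that equals $s$ near $\gamma$, is positive on $w(\inte D_j)$, and is negative on $w(M\setminus D_j)$ and outside a compact subset of $O_j$. After a small perturbation away from $\gamma$, zero is a regular value of $F$.

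Let $W_j$ be the component of $\{F\ge0\}$ that contains $w(D_j)$. Its boundary is strictly convex for a metric $e^{2f}|dy|^2$ as soon as the outward normal derivative of $f$ is large, and this can be arranged with $\sup|f|$ as small as we wish. The Meeks--Yau theorem gives an embedded disk in $W_j$ that spans $\gamma$ and has Euclidean area less than $A(w,D_j)+\eps/(2m)$.

These $m$ disks are disjoint, and their interiors miss $w(N)$. Together with $w(N)$ they form an embedded copy of $M$, smooth except for creases along the curves $w(\partial D_j)$. The two sheets at a crease leave $\partial W_j$ transversally on opposite sides. So the creases can be rounded with an arbitrarily small change of area and position.
\end{proof}

\section{Proof of Theorem~\ref{thm-area}}\label{sec-area}

Bing's theorem~\cite{Bing} (see also~\cite{Can}) states that every embedding of a compact surface into $\RR^3$ is a uniform limit of embeddings with polyhedral image. Polyhedral surfaces in $\RR^3$ can be smoothed, and homeomorphisms of surfaces are uniform limits of diffeomorphisms~\cite{Mu}. Hence the approximating embeddings may be taken smooth. This settles the case $L(u)=\infty$.

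Suppose $L(u)<\infty$ and fix $\eps>0$. By the definition of $L$, it suffices to find a smooth embedding $v$ with $|v-u|\le C\eps$ and $A(v)\le L(u)+C\eps$, where $C$ is absolute. Take smooth maps $w_k\to u$ with $A(w_k)\to L(u)$. We may assume that their area measures converge weakly to a measure $\mu$ on $M$. The images of these measures under $w_k$ then converge weakly to $\nu=u_*\mu$.

\textbf{Choice of a graph.}
Triangulate $M$ smoothly so that the image of each triangle under $u$ has diameter less than $\eps$. Let $G$ be the $1$-skeleton, which includes $\partial M$. Choose a smooth embedding $\iota_0\colon M\to\inte M$ with $|u\circ\iota_0-u|<\eps$. By Fubini's theorem, a generic small perturbation ensures $\mu(\iota_0(G))=0$. Since $u$ is injective, $K=u(\iota_0(G))$ has a neighborhood $O$ with $\nu(\overline O)<\eps$. Fix $h<\eps$ as in Lemma~\ref{stair}.

By~\eqref{mean} and Lemma~\ref{lines}, there is $t$ such that
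\begin{equation}\label{small-weight}
\int_{\overline O}\omega_{t,\delta}\,d\nu<9\eps
\end{equation}
for arbitrarily small values of $\delta$, and every line of $\Lambda_t$ satisfies the conclusion of Lemma~\ref{lines}. The intersection of $u^{-1}(\Lambda_t)$ with a compact neighborhood of $\iota_0(M)$ in $\inte M$ is a finite union of totally disconnected compact sets, so it is totally disconnected. It is therefore covered by the interiors of finitely many disjoint closed disks of arbitrarily small diameter. A diffeomorphism supported in slightly larger disks moves $\iota_0(G)$ off these disks. We obtain a smooth embedding $\iota\colon M\to\inte M$ such that $\tilde u=u\circ\iota$ satisfies
\[
|\tilde u-u|<\eps,\qquad \tilde u(G)\cap\Lambda_t=\emptyset,\qquad\dist(y,K)<h\quad\text{for }y\in\tilde u(G).
\]

Choose $\delta$ satisfying~\eqref{small-weight} and so small that no point of $\tilde u(G)$ lies within $2\delta$ of two walls. Let $S$ be the map from Lemma~\ref{stair}. By (b), $DS$ has rank at most one on an open set $V\supset\tilde u(G)$. By (a), (c) and~\eqref{small-weight},
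\begin{equation}\label{area-S}
\limsup_{k\to\infty}A(S\circ w_k)\le L(u)+C\eps.
\end{equation}

\textbf{Combining the two approximations.}
Choose a smooth closed disk $D_j$ in the interior of each triangle, so large that $N=M\setminus\bigcup\inte D_j$ lies in $\tilde u^{-1}(V)$. Let $\zeta\colon M\to[0,1]$ be smooth, equal to $1$ near $N$, and supported in $\tilde u^{-1}(V)$. Bing's theorem gives smooth embeddings $b_k\to\tilde u$. Put
\[
f_k=\zeta\,b_k+(1-\zeta)\,w_k\circ\iota.
\]
These maps converge uniformly to the injective map $\tilde u$, so
\[
\sup\{\dist(x,x')\colon f_k(x)=f_k(x')\}\to0.
\]
For large $k$, two points with the same image cannot lie in different disks $D_j$. If one of them is near $N$, then both lie where $f_k=b_k$, and they coincide. Thus $f_k$ satisfies (i) and (ii) of Lemma~\ref{dehn}.

For large $k$ the map $f_k$ sends the support of $\zeta$ into $V$, so $S\circ f_k$ has zero area there. Elsewhere $f_k=w_k\circ\iota$. Hence $A(S\circ f_k)\le A(S\circ w_k)$. Fix a large $k$, and then a diffeomorphism $S'$ that is $C^1$ close to $S$. By~\eqref{area-S}, the map $w=S'\circ f_k$ satisfies
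\[
A(w)\le L(u)+C\eps,\qquad|w-u|\le C\eps,\qquad\diam w(D_j)\le C\eps.
\]
It also satisfies (i) and (ii). Lemma~\ref{dehn} now provides $v$, and Theorem~\ref{thm-area} is proved.

\section{Length estimates on a grid}\label{sec-length}

Convergence of areas gives no bound on the lengths of given curves: the image of an edge may cross a wall back and forth many times. We show that the edge can be rerouted so as to cross essentially once. The detour runs along level sets to a segment in the conformal parameter disk, where the convergence is strong.

\begin{lemma}\label{gate}
Let $\Delta\subset\RR^2$ be a closed round disk and $u\colon\Delta\to\RR^3$ an embedding of class $W^{1,2}$. Let $v_k$ be smooth maps with $v_k\to u$ uniformly and $A(v_k)\to A(u)$. Let $e\subset\inte\Delta$ be a closed horizontal or vertical segment on which $u$ is absolutely continuous. Fix a unit vector $\xi$ and put $H=\xi\cdot u$, $H_k=\xi\cdot v_k$.

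After passing to a subsequence, almost every $s\in\RR$ has the following property. Let $x$ be an interior point of $e$ with $H(x)=s$, let $U$ be a sufficiently small open coordinate square centered at $x$, and let $h,\eta>0$. If $\delta$ is small enough, and $k$ is large enough depending on $\delta$, then the two points of $e\cap\partial U$ are joined by a polygonal crosscut of $U$ along which $\psi_\delta(H_k-s)$ has total variation at most $(1+\eta)h$.
\end{lemma}

\begin{proof}
Take $\phi_k$ and $\phi$ from Lemma~\ref{morrey}. Passing to a further subsequence and using Fubini's theorem, we find countable dense families of horizontal and of vertical chords $\alpha_n$ of $\overline\DD$ such that
\begin{equation}\label{chords}
H_k\circ\phi_k\to H\circ\phi\quad\text{in }W^{1,2}(\alpha_n)\text{ for every }n.
\end{equation}

\textit{The exceptional values.}
Call a point \emph{regular} for an absolutely continuous function of one variable if it is a Lebesgue point of the derivative and the derivative there is nonzero. The values taken at the other points form a null set. We discard these values for $H|_e$ and for each function $H\circ\phi|_{\alpha_n}$.

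For $x\in e$ and rational $0<\rho<\dist(e,\partial\Delta)$, let $\Gamma_\rho(x)$ be the component of $\{H=H(x)\}\cap\overline B(x,\rho)$ that contains $x$. The set
\[
\Pi_{\rho,n}=\{(x,z)\in e\times\alpha_n\colon\phi(z)\in\Gamma_\rho(x)\}
\]
is compact, because Hausdorff limits of continua are continua. For closed intervals $I\subset e$ and $I'\subset\alpha_n$ with rational endpoints, the set
\begin{equation}\label{value-set}
\{H(x)\colon(x,z)\in\Pi_{\rho,n}\cap(I\times I')\}
\end{equation}
is therefore compact. From each of these countably many sets we discard the values that are not its points of density. In total we have discarded a null set. Let $s$ be any other value, and let $H(x)=s$.

\textit{A segment that crosses the level $s$.}
Take $U$ so small that $\overline U\subset\inte\Delta$, the segment $e$ crosses $U$, and on $e\cap\overline U$ the difference quotients of $H$ at $x$ are between $0.9$ and $1.1$ times the derivative at $x$. Choose a rational $\rho$ with $\overline B(x,3\rho)\subset U$.

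The continuum $\Gamma_\rho(x)$ is nondegenerate. Otherwise arbitrarily small Jordan curves around $x$ would miss $\{H=s\}$, which is impossible because they meet $e$ on both sides of $x$. Hence $\phi^{-1}(\Gamma_\rho(x))$ is a nondegenerate continuum in $\DD$, and it contains a point $z$ of some chord $\alpha_n$. This point is regular for $H\circ\phi|_{\alpha_n}$.

Choose intervals $I\subset B(x,\rho)$ and $I'$ that contain $x$ and $z$ in their interiors. Make $I'$ so short that the difference quotients of $H\circ\phi$ at $z$ are between $0.9$ and $1.1$ times the derivative at $z$. The value $s$ is a point of density of~\eqref{value-set}. So for every small $\delta$ there are $(x_\pm,z_\pm)\in\Pi_{\rho,n}\cap(I\times I')$ such that
\[
s_\pm:=H(x_\pm)=H(\phi(z_\pm))\qquad\text{satisfy}\qquad2\delta\le\pm(s_\pm-s)\le3\delta.
\]
The points $x_\pm$ lie on opposite sides of $x$. The points $z_\pm$ lie on opposite sides of $z$, at distance $O(\delta)$ from it. Since $z$ is regular, the negative variation of $H\circ\phi$ from $z_-$ to $z_+$ is $o(\delta)$ as $\delta\to0$. Also $\phi([z_-,z_+])\subset U$ for small $\delta$.

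\textit{The crosscut.}
Let $V_\pm$ be the component of the open set $U\cap\{\pm(H-s)>3\delta/2\}$ that contains $x_\pm$. It contains $\Gamma_\rho(x_\pm)$, hence $\phi(z_\pm)$, and hence $\phi_k(z_\pm)$ for large $k$. It also contains the part of $e\cap U$ beyond $x_\pm$, because $2\cdot0.9/1.1>3/2$. For large $k$ the function $\psi_\delta(H_k-s)$ equals $\pm h/2$ on the part of $V_\pm$ where $|H-s|<h/2$. We include $\sup_U|H-s|<h/2$ in the smallness required of $U$, so that this part is all of $V_\pm$.

Join the two points of $e\cap\partial U$ by a polygonal path in $V_-$, followed by the smooth arc $\phi_k([z_-,z_+])$, followed by a polygonal path in $V_+$. Only the middle part contributes to the variation of $\psi_\delta(H_k-s)$. The net increase there is $h$. By~\eqref{chords}, the upper limit of the total variation as $k\to\infty$ is at most
\[
h+2\sup\psi_\delta'\cdot o(\delta)=h+o(1),\qquad\delta\to0.
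\]
Replace the middle part by a fine inscribed polygon and erase the loops.
\end{proof}

Thus the permitted size of $U$ in Lemma~\ref{gate} depends on $x$ and $h$, while the exceptional set of values does not depend on $h$. The use of a generic grid in the target to straighten the image of a grid in the source is familiar from the planar theory~\cite{DPP}.

\begin{proposition}\label{lengths}
Let $M\subset\RR^2$ be a compact smooth surface and $u\colon M\to\RR^3$ an embedding of class $W^{1,2}$. Let $G\subset\inte M$ be a finite graph with horizontal and vertical edges, on each of which $u$ is absolutely continuous. Then there are smooth embeddings $v_k\colon M\to\RR^3$ and piecewise linear homeomorphisms $\beta_k$ of $\RR^2$, supported in $\inte M$, such that $v_k\to u$ and $\beta_k\to\id$ uniformly, $A(v_k)\to A(u)$, and
\[
\ell(v_k\circ\beta_k,e)\to\ell(u,e)\quad\text{for every edge $e$ of $G$.}
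\]
\end{proposition}

\begin{proof}
Area and length are lower semicontinuous, so we only need upper bounds for the total area and the total length. Fix $0<\eps<1/100$. Theorem~\ref{thm-area} gives smooth embeddings $w_k\to u$ with $A(w_k)\to A(u)$. By~\eqref{measures}, the images of their area measures converge weakly to $\nu=u_*(Ju\,dx)$.

\textit{Frames and balls.}
Approximate the derivative $u'$ along $G$ in $L^1$ by a step function. This gives a finite set $Z\subset G$, containing the vertices, that cuts $G$ into open segments $G_j$, together with an orthonormal frame for each $j$ such that
\begin{equation}\label{frames}
\sum_j\int_{G_j}\bigl(|u_1'|+|u_2'|+|u_3'|\bigr)\le\ell(u,G)+\eps.
\end{equation}
Here the coordinates on $G_j$ are taken in the $j$th frame, whose first axis is parallel to the value of the step function. We may assume that each $\overline{G_j}$ lies in the interior of a closed round disk $\Delta_j\subset M$.

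Let $B_r$ be the union of the closed balls of radius $r$ centered at the points of $u(Z)$. Since $u$ is injective, we can choose $\rho<\eps$ so that the balls of $B_{3\rho}$ are disjoint, $\nu(B_{3\rho})<\eps$, and $\int_{G\cap u^{-1}(B_{3\rho})}|u'|<\eps$. Let $R\colon\RR^3\to\RR^3$ be a smooth $3$-Lipschitz map that is the identity outside $B_{2\rho}$, is radial with nondecreasing profile in each ball of $B_{2\rho}$, and collapses each ball of $B_\rho$ to its center. It is a $C^1$ limit of diffeomorphisms.

Choose closed segments $e_j\subset G_j$ such that $u$ maps the rest of $G$ into $B_{\rho/2}$. Choose disjoint open sets $O_j\supset u(e_j)$ with $\sum_j\nu(\overline{O_j})<\eps$. Fix $h<\rho/4$ so small that Lemma~\ref{stair} applies to every pair $u(e_j)\subset O_j$. Given $t$ and $\delta$, let $S$ be equal in $O_j$ to the map of that lemma for the $j$th frame, and to the identity elsewhere. Walls and weights in $O_j$ also refer to the $j$th frame.

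\textit{Choice of the walls.}
A \emph{crossing} is a point of some $e_j$ whose image lies on a wall. Let $n(t)$ be the number of crossings, and let $n'(t)$ be the number of those whose image lies in $B_{3\rho}$. By Banach's indicatrix formula and~\eqref{frames}, the mean over $t$ of $h(n(t)+2n'(t))$ is at most $\ell(u,G)+5\eps$. By~\eqref{mean}, the inequality
\begin{equation}\label{weight-two}
\liminf_{m\to\infty}\sum_j\int_{\overline{O_j}}\omega_{t,1/m}\,d\nu<\sqrt\eps
\end{equation}
fails only on a set of $t$ of relative measure at most $8\sqrt\eps$. Hence a set of $t$ of positive measure satisfies both~\eqref{weight-two} and
\begin{equation}\label{count}
h\bigl(n(t)+2n'(t)\bigr)\le\frac{\ell(u,G)+5\eps}{1-8\sqrt\eps}.
\end{equation}

By~\eqref{measures}, Lemma~\ref{gate} applies to $w_k$ on each $\Delta_j$, with $e=e_j$ and with $\xi$ any vector of the $j$th frame. Pass to a subsequence that works in all these cases. For almost every $t$, the heights of all walls avoid the exceptional values, no endpoint of an $e_j$ is a crossing, and the rectifiable curve $u(e_j)$ misses $\Lambda_t$. Fix such a $t$ satisfying~\eqref{weight-two} and~\eqref{count}.

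\textit{Rerouting.}
Around the crossings choose disjoint squares $U$ as in Lemma~\ref{gate}, of diameter less than $\eps$. Make each so small that it meets $G$ only in the relevant $e_j$, and that $u(\overline U)$ has diameter less than $h/2$ and meets only one wall.

Now choose $\delta=1/m$ for which the sum in~\eqref{weight-two} is less than $\sqrt\eps$. Take it so small that Lemma~\ref{gate} applies in every $U$ with $\eta=\eps$, each $u(\overline U)$ is farther than $\delta$ from all walls but one, and each $u(e_j\setminus\bigcup U)$ is farther than $\delta$ from all walls. For large $k$, the piecewise linear Schoenflies theorem gives a homeomorphism $\beta$, supported in the closed squares, that takes each $G\cap U$ to the crosscut of Lemma~\ref{gate}.

For large $k$ the map $R\circ S\circ w_k\circ\beta$ has zero length on $G\setminus\bigcup U$. On the segments $e_j$ this follows from Lemma~\ref{stair}(b), and on the rest of $G$ it holds because $S\circ w_k$ takes values in $B_\rho$. On each crosscut only one coordinate of $S\circ w_k$ varies, so its length is at most $(1+\eps)h$. The map $R$ multiplies this length by at most $3$, and it has no effect unless the crossing is counted by $n'(t)$. Thus
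\[
\ell(R\circ S\circ w_k\circ\beta,G)\le(1+\eps)\,\frac{\ell(u,G)+5\eps}{1-8\sqrt\eps}.
\]
By Lemma~\ref{stair}(c) and the choices of $\delta$ and $\rho$,
\[
\limsup_{k\to\infty}A(R\circ S\circ w_k)\le A(u)+C\sqrt\eps.
\]
Also $|R\circ S-\id|\le3\eps$. Fix a large $k$ and replace $R\circ S$ by a diffeomorphism that is $C^1$ close to it. Letting $\eps\to0$ gives the required sequence.
\end{proof}

\section{Reparameterization of a square}\label{sec-square}

Let $T\subset\CC$ be a closed parallelogram centered at $0$. Denote by $\MM(T)$ the class of $W^{1,2}$ maps $T\to T$ that are uniform limits of homeomorphisms fixing $\partial T$ pointwise.

Consider a conformal structure $\sigma$ on $\CC$ whose Beltrami coefficient has norm less than $1$ and vanishes outside $T$. Let $g$ be the principal solution of the Beltrami equation~\cite[Chapter 5]{AIM}. It is a quasiconformal homeomorphism of $\CC$, conformal from $\sigma$ to the standard structure, with $g(z)=z+O(1/z)$. The energy with respect to $\sigma$ is
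\[
E_\sigma(f,X)=E(f\circ g^{-1},g(X)).
\]
If $f$ is bi-Lipschitz on $X$ and $\sigma$ is the structure induced by $f$ there, then $E_\sigma(f,X)=2A(f,X)$.

The conformal parameterization $g^{-1}$ has the right energy but the wrong boundary values. We correct it by composing with an extension of the boundary correspondence, as in the extension theorem of~\cite{Ko}. The flat exterior of $T$ serves as a collar in which that correspondence is controlled; compare the use of a collar in~\cite{Cr}.

\begin{lemma}\label{correct}
Let $f\colon T\to\RR^3$ be Lipschitz, with speed at most $b$ on $\partial T$. There is $\phi\in\MM(T)$ such that
\begin{equation}\label{corrected}
E(f\circ\phi)\le K\bigl(E_\sigma(f,T)+C(\lambda^2-1)b^2\bigr),
\end{equation}
where $K=2$, and $\lambda$ and $C$ depend only on $T$.

Moreover, for every $\eta>0$ there is $\theta\in(0,1)$, depending only on $\eta$ and $T$, with the following property. If some Lipschitz map $\pi\colon\CC\to\CC$ satisfies
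\begin{equation}\label{test}
\pi=\id\ \text{ outside }(1+\theta)T,\qquad E_\sigma(\pi,2T)\le2|2T|+\theta,
\end{equation}
then~\eqref{corrected} can be achieved with $K=\lambda=1+\eta$.
\end{lemma}

\begin{proof}
Suppose $\Psi$ is a $K$-quasiconformal homeomorphism of $\CC$ that agrees with $g$ outside $\lambda T$. Let $r_T$ be the radial retraction of $\CC$ onto $T$, and put
\[
\phi(z)=r_T\bigl(g^{-1}(\Psi(\lambda z))\bigr),\qquad z\in T.
\]
Then $\phi\in\MM(T)$ and $E(f\circ\phi)\le KE_\sigma(f\circ r_T,\lambda T)$, which implies~\eqref{corrected}.

We take $\Psi(z)=z+\chi(z)(g(z)-z)$, where $\chi$ is a smooth cutoff that vanishes on $\frac{1+\lambda}2T$ and equals $1$ outside $\lambda T$. It remains to make $D\Psi$ uniformly close to the identity. Since $g$ is univalent outside $T$, the area theorem gives
\begin{equation}\label{area-theorem}
|g(z)-z|\le C/|z|,\qquad|g'(z)-1|\le C/|z|^2
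\end{equation}
for large $|z|$, uniformly in $\sigma$. The first assertion follows by taking $\lambda$ large.

Assume~\eqref{test} and let $p=\pi\circ g^{-1}$. This map is holomorphic outside $g(2T)$, and the integral of $\det Dp$ over $g(2T)$ equals $\int_{2T}\det D\pi=|2T|$. Since $|Dp|^2-2\det Dp=4|\bar\partial p|^2$, we have $\int_\CC|\bar\partial p|^2\le\theta/4$. The derivative of $p-\id$ is square integrable over $\CC$, so $\int_\CC|\partial p-1|^2=\int_\CC|\bar\partial p|^2$. Outside $g((1+\theta)T)$ we have $p=g^{-1}$, and a change of variables yields
\[
\int_{\CC\setminus(1+\theta)T}|g'-1|^2\le\theta/4.
\]
Thus $g'\to1$ uniformly outside $(1+\eta/2)T$ as $\theta\to0$. Together with~\eqref{area-theorem}, this gives $g-\id\to0$ uniformly there. For $\lambda=1+\eta$ and small $\theta$, the map $\Psi$ is therefore $(1+\eta)$-quasiconformal.
\end{proof}

Call a linear map $P\colon\RR^2\to\RR^3$ \emph{admissible} if its kernel is not a coordinate axis.

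\begin{proposition}\label{square}
Let $Q=[-\frac12,\frac12]^2$, and let $w\colon Q\to\RR^3$ be a bi-Lipschitz embedding with constant speed on each side of $Q$.
\begin{itemize}
\item[(a)] There is $\phi\in\MM(Q)$ with $E(w\circ\phi)\le C\bigl(A(w)+\ell(w,\partial Q)^2\bigr)$, where $C$ is absolute.
\item[(b)] For every admissible $P$ and every $\eps>0$ there is $\delta=\delta(P,\eps)>0$ with the following property. If
\begin{equation}\label{good}
\begin{gathered}
|w-P|<\delta\ \text{ at the vertices},\qquad A(w)<JP+\delta,\\
\ell(w,e)<\ell(P,e)+\delta\ \text{ for each side }e,
\end{gathered}
\end{equation}
then there is $\phi\in\MM(Q)$ with $E(w\circ\phi)\le|P|^2+\eps$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (a) is Lemma~\ref{correct} with $f=w$ and with $\sigma$ induced by $w$ on $Q$. It implies (b) for $P=0$.

Let $P\ne0$. Below, $C$ depends only on $P$, and $o(1)$ refers to $\delta\to0$. If $e$ is a side from $a$ to $a'$, then constant speed and~\eqref{good} give
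\[
\int_e|w'-P'|^2=\ell(w,e)^2-2\langle w(a')-w(a),Pa'-Pa\rangle+\ell(P,e)^2=o(1).
\]
So $w\to P$ in $W^{1,2}(\partial Q)$ and uniformly on $\partial Q$, with bounded speed. Fix a small $\eta>0$.

\textit{The case of rank two.}
Identify the plane $P(\RR^2)$ isometrically with $\CC$. Let $T=P(Q)$ and $f=w\circ P^{-1}$, and let $\sigma$ be induced by $f$ on $T$. On $T$ define $\pi$ as $f$ followed by the orthogonal projection onto $\CC$. Then $E_\sigma(\pi,T)\le2A(w)\le2|T|+o(1)$.

On $\partial T$ the map $\pi-\id$ has bounded speed and size $o(1)$. By interpolation along rays, it extends to the exterior of $T$ with bounded derivative and with support in a collar of width $o(1)$. Hence~\eqref{test} holds for small $\delta$, and there is $\phi_0\in\MM(T)$ with
\[
E(f\circ\phi_0)\le2|T|+C\eta+o(1).
\]
The integral of $D(f\circ\phi_0)$ depends only on the boundary values. It therefore tends to $|T|I$, where $I$ is the inclusion of $\CC$ into $\RR^3$. Expanding the square, we get $\int_T|D(f\circ\phi_0)-I|^2\le C\eta+o(1)$. So $\phi=P^{-1}\circ\phi_0\circ P$ satisfies $\int_Q|D(w\circ\phi)-P|^2\le C\eta+o(1)$, which proves (b) in this case.

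\textit{The case of rank one.}
Rotate the coordinates in the source and in the target so that $P(x)=(ax_1,0,0)$ with $a=|P|$. By admissibility, no side of $Q$ is now vertical. Thus $Q$ is the region between the graphs of two piecewise linear functions $q_-\le q_+$ of $x_1$ that agree at the ends of their interval. For small $\tau>0$ let
\[
\Sigma=\{x\in Q\colon x_2\le q_-+\tau(q_+-q_-)\},\qquad
\kappa(x)=\Bigl(x_1,\ \min\Bigl(q_-+\frac{x_2-q_-}\tau,\ q_+\Bigr)\Bigr).
\]
The map $\kappa$ is Lipschitz, belongs to $\MM(Q)$, and is bi-Lipschitz from $\Sigma$ onto $Q$.

Put $f=w\circ\kappa$. Let $\sigma$ be induced by $f$ on $\Sigma$ and standard elsewhere. On $Q\setminus\Sigma$ we have $f(x)=w(x_1,q_+(x_1))$, which tends to $P$ in $W^{1,2}$. On $\Sigma$ we have $E_\sigma(f,\Sigma)=2A(w)=o(1)$. Hence
\begin{equation}\label{rank-one}
E_\sigma(f,Q)\le|P|^2+o(1).
\end{equation}

Extend $q_-$ to a Lipschitz function on $\RR$, and define $\pi=(f_1/a,\ q_-(f_1/a))$ on $\Sigma$. Then $E_\sigma(\pi,\Sigma)\le CE_\sigma(f,\Sigma)=o(1)$. The boundary of $\Sigma$ consists of two Lipschitz graphs with common endpoints. On each of them $\pi-\id$ has speed at most $C$ and, for small $\delta$, size at most $C\tau$. Continue both graphs horizontally past their endpoints, and let these values decay linearly to zero there over a distance $\tau$. Then let them decay linearly over a vertical distance $\tau$ above the upper graph and below the lower one. This extends $\pi-\id$ to the exterior of $\Sigma$, with derivative at most $C$ and with support within distance $C\tau$ of $\Sigma$. Consequently
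\[
E_\sigma(\pi,2Q)\le2|2Q|+C\tau+o(1).
\]
Choosing first $\tau$ and then $\delta$ small, we obtain~\eqref{test}. Lemma~\ref{correct} and~\eqref{rank-one} give $\phi_0\in\MM(Q)$ with $E(f\circ\phi_0)\le|P|^2+C\eta+o(1)$. Take $\phi=\kappa\circ\phi_0$.
\end{proof}

\section{Proof of Theorem~\ref{thm-energy}}\label{sec-energy}

Since $\Omega$ is Lipschitz, the flow of a suitable smooth vector field carries $\overline\Omega$ into $\Omega$ for small positive times. The compositions of $u$ with this flow converge to $u$ uniformly and in $W^{1,2}(\Omega)$. So we may assume that $u$ is a $W^{1,2}$ embedding of a neighborhood of $\overline\Omega$. After a rotation we may also assume that $Du(x)$ is admissible for almost every $x$, because only countably many lines can be the kernel of $Du$ on a set of positive measure.

Fix $\eps>0$. Choose a compact smooth planar surface $M$ in the domain of $u$ with $\overline\Omega\subset\inte M$, $|M|\le|\Omega|+1$ and $E(u,M)\le E(u,\Omega)+\eps$. It suffices to find a smooth embedding $v$ of a neighborhood of $\overline\Omega$ such that
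\begin{equation}\label{goal}
\sup_{\overline\Omega}|v-u|\le C\eps,\qquad E(v,\Omega)\le E(u,M)+C\eps,
\end{equation}
with $C$ independent of $\eps$. Indeed, as $\eps\to0$ such maps converge to $u$ weakly in $W^{1,2}(\Omega)$, and the energy bound makes the convergence strong.

\textbf{Choice of a grid.}
We separate good and bad squares, as in~\cite{HP}. Consider a coordinate grid of small mesh $r$. Let $\mathcal Q$ be the family of its closed squares that meet $\overline\Omega$, and let $G$ be the union of their sides. For $x\in Q\in\mathcal Q$ put
\[
\Theta(x)=\frac1{r^2}\int_Q|Du-Du(x)|^2+\frac1r\int_{\partial Q}|Du-Du(x)|^2,
\]
and put $\Theta=0$ elsewhere. The mean of $\int\Theta$ over translations of the grid tends to zero with $r$. This is clear if $Du$ is replaced by a continuous field. It follows in general by density, since the mean is bounded by a constant times the squared $L^2$ norm of the field. We can thus choose grids with $r\to0$ such that $\Theta\to0$ in $L^1$ and almost everywhere, and $u$ is absolutely continuous on the edges, with derivative given by $Du$.

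We transfer maps on a square $Q$ to the unit square by dividing distances in the source and target by $r$. Call $Q$ \emph{good} if there is an admissible $P$ such that
\[
|P|^2\le r^{-2}E(u,Q)+\eps
\]
and the rescaled map $u|_Q$, after a translation, satisfies~\eqref{good} with $\delta=\delta(P,\eps)$. Call the other squares \emph{bad}. If $Du(x)$ is admissible and $\Theta(x)\to0$, then the square containing $x$ is eventually good, with $P=Du(x)$. Therefore the measure of the union $B$ of the bad squares tends to zero, and
\[
\sum_{Q\text{ bad}}\bigl(A(u,Q)+\ell(u,\partial Q)^2\bigr)\le C\int_B\bigl(|Du|^2+\Theta\bigr)\to0.
\]
Fix a grid for which this sum is less than $\eps$, the $10r$-neighborhood of $\overline\Omega$ lies in $M$, and $|u(x)-u(x')|<\eps$ whenever $|x-x'|\le3r$.

\textbf{Construction of the embedding.}
Take $v_k$ and $\beta_k$ from Proposition~\ref{lengths}. By~\eqref{measures} and $\beta_k\to\id$,
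\[
\limsup_{k\to\infty}A(v_k\circ\beta_k,Q)\le A(u,Q),\qquad Q\in\mathcal Q.
\]
The lengths of the sides and the values at the vertices converge as well. Fix $k$ so large that $|v_k-u|<\eps$, $|\beta_k-\id|<r$, the map $v_k\circ\beta_k$ satisfies~\eqref{good} on every good square, and its sum over the bad squares is less than $\eps$.

The speed of $v_k\circ\beta_k$ on each edge of $G$ is bounded above and below. A bi-Lipschitz reparameterization of each edge makes it constant. Extend these reparameterizations by the identity to the other edges of the grid, and conically to the squares. This gives a bi-Lipschitz homeomorphism $\beta'$ of $\RR^2$ that preserves every square. Composing with $\beta'$ does not change the areas of the squares, the lengths of their sides or the values at their vertices.

Apply Proposition~\ref{square} to $v_k\circ\beta_k\circ\beta'$, using (b) on the good squares and (a) on the bad ones. The resulting maps fix the sides. They combine to a map $\phi$, which we extend by the identity to $\RR^2$. Then $\Phi=\beta_k\circ\beta'\circ\phi$ is a monotone $W^{1,2}$ map of a large closed disk onto itself, $|\Phi-\id|<\frac52r$, and
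\[
E(v_k\circ\Phi,\Omega)\le\sum_{Q\text{ good}}\bigl(E(u,Q)+2\eps r^2\bigr)+C\eps\le E(u,M)+C\eps.
\]

By the theorem of Iwaniec and Onninen~\cite[Theorem 1.3]{IO}, combined with~\cite{IKO2}, every monotone $W^{1,2}$ map of a closed disk onto itself is a uniform and strong $W^{1,2}$ limit of diffeomorphisms $\Phi_j$ of the open disk. For large $j$ the map $v_k\circ\Phi_j$ is a smooth embedding of a neighborhood of $\overline\Omega$. Since $v_k$ is smooth, these maps converge to $v_k\circ\Phi$ uniformly and in $W^{1,2}(\Omega)$. So they satisfy~\eqref{goal} for large $j$, and Theorem~\ref{thm-energy} is proved.

\section{Examples, remarks, and questions}\label{sec-examples}

Theorem~\ref{thm-energy} cannot be reduced to the three-dimensional Ball--Evans problem by thickening the surface.

\begin{example}\label{wild}
There are bi-Lipschitz embeddings of the sphere into $\RR^3$ with wild image~\cite[Theorem 7.2.1]{GMP}. Restrict one of them to a coordinate disk centered at a point where it is not locally flat. The restriction satisfies the assumptions of Theorem~\ref{thm-energy}. It does not extend to an injective continuous map of any three-dimensional neighborhood of the center, since such an extension would flatten the surface there.
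\end{example}

It would not be enough in \S\ref{sec-area} to know that the boundary of each cell is short and unknotted. There are unknotted curves of length $1$ for which the least area of an embedded spanning disk is arbitrarily large~\cite{HLT}, although each of them bounds a singular disk of area less than $1$. For the same reason, the condition $w^{-1}(w(U))=U$ cannot be dropped from Lemma~\ref{dehn}.

Theorem~\ref{thm-energy} excludes a Lavrentiev gap for membrane energies of quadratic growth. If $W$ is continuous and $|W(x,y,\xi)|\le C(1+|\xi|^2)$, then $\int_\Omega W(x,u,Du)$ is continuous in $W^{1,2}$. Its infimum over the embeddings of class $W^{1,2}$ in any uniformly open set of maps therefore equals its infimum over the smooth embeddings in that set.

Our proof uses the exponent $2$ in Lemma~\ref{morrey} and throughout \S\ref{sec-square}, and it gives no result for other exponents. It also moves the boundary, since $u$ need not be smooth there.

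\begin{question}
In Theorem~\ref{thm-energy}, can one require $v_k=u$ on $\partial\Omega$, if the embeddings $v_k$ need only be smooth in $\Omega$?
\end{question}

Bing's theorem has a counterpart for hypersurfaces in dimensions $n\ge5$, with locally flat approximations~\cite{AC}. Our control of area rests on Dehn's lemma, which is specific to three dimensions.

\begin{question}
Suppose an embedding of a closed $(n-1)$-manifold into $\RR^n$, $n\ge4$, is a uniform limit of smooth embeddings. Can these be chosen so that their volumes converge to its Lebesgue area?
\end{question}

\end{document}
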